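\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Br}{\operatorname{Br}}
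\newcommand{\SB}{\operatorname{SB}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\WR}{\mathrm{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}


\begin{document}

\title[Fields of definition of principal bundles]
{Fields of definition\\ of principal bundles on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Principal bundles, essential dimension, genericity theorem,
gerbes, Severi-Brauer varieties, Weil transfer, canonical dimension}
\subjclass[2020]{14D23, 14H60, 16K50, 20G15}

\begin{abstract}
We determine the essential dimension of the stack of principal $G$-bundles
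on a pointed curve of genus at least two, for every reductive group $G$ in
characteristic zero. It is the number of moduli plus a correction term
which does not depend on the curve. For split groups and for groups of
unitary similitudes we express this term through the canonical dimension of
Severi-Brauer varieties and their Weil transfers. This gives a closed
formula at every prime, and the exact essential dimension for all split
simple groups outside type $A$. Along the way we prove the genericity
theorem for stacks of principal bundles, although their automorphism groups
are not reductive.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective curve of genus $g \geqslant 2$ over a field
$k$ of characteristic $0$, let $G$ be a connected reductive $k$-group with
center $Z$, and let $P$ be a principal $G$-bundle on $C_K$ for some field
extension $K/k$. If $K$ is algebraically closed and $P$ is stable, then $P$
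is determined by a point of the moduli space, and so it can be written down
using at most $(g-1)\dim G + \dim Z$ independent parameters. In general
this count breaks down: unstable bundles have no moduli space, and over a
non-closed field a bundle need not be defined over its field of moduli. The
number of parameters that $P$ really requires is its essential dimension
$\ed(P)$. The problem is to find the supremum $\ed(\Bun_G)$ of these
numbers over all $K$ and $P$.

Upper bounds for $\SL_n$ and $\GL_n$ were found by Dhillon and
Lemire~\cite{DL} and by Biswas, Dhillon and Lemire~\cite{BDL}. Biswas,
Dhillon and Hoffmann~\cite{BDH} showed that for vector bundles the maximum
is attained at the generic bundle, and gave an upper bound which is sharp
whenever a conjecture from~\cite{CKM} holds for the algebra involved. The
symplectic group was treated by Dhillon and Roy Chowdhury~\cite{DR}. To our
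knowledge the problem has remained open for spinor groups and for all
exceptional groups. The method of~\cite{BDH} relies on endomorphism
algebras, which a principal bundle does not have. The genericity theorems
of Brosnan, Reichstein and Vistoli~\cite{BRV, RV} do not apply either,
because they require reductive automorphism groups. Without this hypothesis
their conclusion can fail; see~\cite{RV, BDH, Scavia}.

In this paper we treat all reductive groups at once. In
Section~\ref{sect.upper} we show that if $G$ is adjoint, then
$\ed(P) \leqslant (g-1)\dim G$ for every $P$, however unstable. In
Section~\ref{sect.generic} we deduce the genericity theorem for every
connected component of $\Bun_G$, with $G$ and $C$ arbitrary. If $C$ has a
$k$-point, it leads to the formula
\[ \ed(\Bun_G) = (g-1)\dim G + \dim Z + e(G) \, , \]
where $e(G)$ is the largest essential dimension of the gerbe of liftings to
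$G$ of a $G/Z$-torsor over a field; see Theorem~\ref{thm.pointed}. For
split $G$ and a prime $p$ we then obtain
\[ \ed_p(\Bun_G) = (g-1)\dim G + \min \sum_i n(\chi_i)_p \, ; \]
see Theorem~\ref{thm.split}. Here $n(\chi)_p$ is the largest power of $p$
dividing the dimension of every representation of $G$ with central
character $\chi$, and the $\chi_i$ are characters of $Z$ which form a basis
modulo $p$. The same number is equal to $\ed(\Bun_G)$ if $Z$ is a finite
$p$-group. In the last section we list the resulting values. For example,
for the split simply connected groups of types $B_n$, $E_6$, $E_7$ and
$E_8$, the essential dimension exceeds $(g-1)\dim G$ by exactly $2^n$,
$27$, $8$ and $0$, respectively.

The strategy has a parallel in the work of Karpenko and Reichstein~\cite{KR} on
representations of finite groups. They pass to the field of character
values, describe the remaining obstruction to descent by Schur indices, and
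measure it by the canonical dimension of a product of Weil transfers of
Severi-Brauer varieties. We work with the field of moduli
in place of the field of character values. For the center of $G$ a similar
description gives the correction term, which for unitary similitudes we
compute by their incompressibility theorem; see Section~\ref{sect.gerbes}. For the rest of the
automorphism group, a Schur index argument in Section~\ref{sect.rep}
produces a small faithful representation which is defined over the field of
moduli. The parameters that this representation costs are then paid for by
the moduli that a bundle with automorphisms lacks. The latter are counted
in Section~\ref{sect.moduli}, by a method modelled on~\cite[\S2.10]{BD}
and~\cite[\S6]{BDH}.

\section{Notation and preliminaries}
\label{sect.prel}

All fields have characteristic $0$. We fix a base field $k$ and a smooth
projective geometrically connected $k$-curve $C$ of genus $g \geqslant 2$.
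The letter $G$ stands for a connected reductive $k$-group, $Z$ for its
center, and $\overline{G}$ for $G/Z$. Stacks are algebraic, quasi-separated
and locally of finite type over a field.

\subsection{Essential and canonical dimension}

Let $p$ be a prime or $0$. A finite field extension is {\em prime to $p$}
if $p$ does not divide its degree; for $p = 0$ we take this to mean that
the extension is trivial. For a prime $p$ we write $n_p$ for the largest
power of $p$ dividing $n$.

Let $\cY$ be a stack over a field $F$ and $\xi \in \cY(K)$ for some $K/F$.
We say that $\xi$ {\em descends} to an intermediate field $K_0$ if it is
isomorphic to the base change of an object of $\cY(K_0)$. The number
$\ed_p(\xi)$ is the least value of $\trdeg_F(K_0)$ such that $\xi_{K'}$
descends to $K_0$ for some prime to $p$ extension $K'/K$. The supremum of
these numbers over all $K$ and $\xi$ is $\ed_p(\cY)$.

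For a smooth projective $F$-variety $X$, the same definition applies to the
detection functor of $X$, whose value on $K$ is a point if
$X(K) \neq \emptyset$ and is empty otherwise. The result is denoted by
$\cd_p(X)$. We write $\ed = \ed_0$ and $\cd = \cd_0$. Thus a statement
about $\ed_p$ covers the absolute essential dimension as well, unless $p$
is said to be prime. For background see~\cite{merkurjev-survey}.

\subsection{Fields of moduli}

Let $\cY$ be a stack over $k$. An object $\xi \in \cY(K)$ determines a
point of $\cY$. The residual gerbe $\cG_\xi$ at this point is a gerbe of
finite type over a subfield $k(\xi) \subset K$, the {\em field of moduli}
of $\xi$; see~\cite[\S11]{LMB} and~\cite[Appendix B]{Rydh}. Every field to
which $\xi$ descends contains $k(\xi)$. We set
\[ t(\xi) := \trdeg_k k(\xi) \, . \]
This number does not change if we enlarge $K$ or replace $k$ by an
algebraic extension. The closure of our point has dimension
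$t(\xi) - \dim \Aut(\xi)$. Hence
\begin{equation} \label{e.dim}
t(\xi) \leqslant \dim \cY + \dim \Aut(\xi) \, ,
\end{equation}
with equality if $\cY$ is irreducible and $\xi$ lies over its generic
point.

\begin{lem} \label{lem.descent}
(a) If $K$ is algebraically closed, then $\xi$ descends to the algebraic
closure of $k(\xi)$ in $K$.

\smallskip
(b) If $\Aut(\xi)$ is unipotent, then $\xi$ descends to $k(\xi)$.
\end{lem}

\begin{proof}
(a) A gerbe of finite type has exactly one isomorphism class of objects
over an algebraically closed field.

(b) It suffices to show that a gerbe with unipotent automorphism groups has
exactly one isomorphism class of objects over every field. If these groups
are commutative, the gerbe is banded by a vector group, whose $H^1$ and
$H^2$ vanish. The general case follows by induction on the dimension, after
rigidifying along the center~\cite[Appendix A]{AOV}.
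\end{proof}

\subsection{Principal bundles}

For a linear algebraic group $H$ we denote by $\Bun_H$ the stack of
$H$-bundles on $C$; see, e.g.,~\cite{Wang}. If $Q$ is an $H$-bundle and $V$
is a representation of $H$, then $Q(V)$ is the associated vector bundle,
and $\ad Q := Q(\Lie H)$. The group $\Aut(Q)$ is linear algebraic, with Lie
algebra $H^0(C, \ad Q)$. If $H$ is reductive, not necessarily connected,
then $\Bun_H$ is smooth of pure dimension $(g-1)\dim H$.

\section{Gerbes, Severi-Brauer varieties and Weil transfers}
\label{sect.gerbes}

In this section $\cX$ is a gerbe over a field $F$, banded by a group $Z$ of
multiplicative type. Recall that $\cX(K) \neq \emptyset$ if and only if the
class of $\cX$ dies in $H^2(K, Z)$. In this case $H^1(K, Z)$ acts simply
transitively on the set of isomorphism classes in $\cX(K)$.

\begin{lem} \label{lem.laurent}
$\ed_p(\cX_{F((s))}) \geqslant \ed_p(\cX)$.
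\end{lem}

\begin{proof}
Let $\alpha \in \cX(K)$. Suppose that $K'/K((s))$ is prime to $p$ and that
$\alpha_{K'}$ descends to $\beta \in \cX(E)$, where
$F((s)) \subset E \subset K'$. We have to show that
$\ed_p(\alpha) \leqslant \trdeg_{F((s))}(E)$.

The $s$-adic valuation extends uniquely to $K'$. Since $s \in E$, the
ramification index $e$ of $K'/E$ is prime to $p$ (and $e = 1$ if $p = 0$).
Adjoin to $E$ and $K'$ an $e$th root of a uniformizer of $E$, chosen so
that its degree over $K'$ is prime to $p$. This extension of $K'$ is
unramified. We may thus assume that $E$ and $K'$ have a common uniformizer
$\pi$. Their residue fields $\kappa \subset \kappa'$ satisfy
$\trdeg_F(\kappa) \leqslant \trdeg_{F((s))}(E)$, and $\kappa'/K$ is prime
to $p$. Set
\[ \Omega := \bigcup_n \widehat{E}(\pi^{1/n}) \; \subset \;
\Omega' := \bigcup_n K'(\pi^{1/n}) \, . \]
The valuation rings $\cO \subset \cO'$ of these fields are henselian, with
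residue fields $\kappa \subset \kappa'$.

We claim that $\cX(\cO) \to \cX(\Omega)$ is bijective on isomorphism
classes, and likewise for $\cO'$. Identify $\kappa$ with a coefficient
field of $\widehat{E}$ containing $F$. By Hensel's lemma
$\cX(\kappa) \to \cX(\cO)$ is bijective on isomorphism classes. On the
other hand, $\overline{\Omega} = \Omega \otimes_\kappa \overline{\kappa}$,
and the Galois module $\overline{\Omega}^{\,*}$ is the product of
$\overline{\kappa}^{\,*}$ and a uniquely divisible module. Hence
$H^i(\kappa, Z) \simeq H^i(\Omega, Z)$ for $i = 1, 2$, and the claim
follows.

By the claim, $\beta_\Omega$ extends to $\cO$, and the extension is
isomorphic to $\alpha$ over $\cO'$. Passing to residue fields, we see that
$\alpha_{\kappa'}$ descends to $\kappa$.
\end{proof}

Part (a) of the next proposition is the analogue for gerbes
of~\cite[Theorem 8.4]{KR}. Part (b) is known; see~\cite[Theorem 4.1]{BRV},
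\cite[Theorem 3.1]{KM} and~\cite{Lotscher}. We recall the argument in the
form we need.

\begin{prop} \label{prop.detection}
(a) Let $Z = \WR_{L/F}(\Gm)$ for an \'etale $F$-algebra $L$, and let $B$ be
an Azumaya $L$-algebra representing the class of $\cX$ in
$H^2(F, Z) = \Br(L)$. Then $\ed_p(\cX) = \cd_p(\WR_{L/F} \SB(B))$.

\smallskip
(b) Let $Z = \Gm^r \times \mu_{n_1} \times \dots \times \mu_{n_s}$, where
$1 < n_1 \mid \dots \mid n_s$. Let $X$ be a product of Severi-Brauer
varieties of the $r + s$ components of the class of $\cX$. Then
\[ \ed_p(\cX) = \cd_p(X) + s(p) \, , \]
where $s(0) := s$, and for a prime $p$, $s(p)$ is the number of $n_i$
divisible by $p$.
\end{prop}

\begin{proof}
(a) Here $H^1(K, Z) = 0$ for every $K/F$, so the functor of isomorphism
classes of $\cX$ is the detection functor of $\WR_{L/F} \SB(B)$.

(b) Note that $\cX(K) \neq \emptyset$ if and only if
$X(K) \neq \emptyset$. Let $\alpha \in \cX(K)$. After a prime to $p$
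extension of $K$, there is an object $\alpha_0$ over a subfield of
transcendence degree at most $\cd_p(X)$. It differs from $\alpha$ by an
element of $\prod_i K^*/K^{*n_i}$. All but $s(p)$ components of this
element die in a further prime to $p$ extension. This proves the inequality
$\leqslant$.

For the opposite inequality put $m := s(p)$. Let $\ell := p$ if $p$ is
prime, and let $\ell$ be a prime dividing every $n_i$ if $p = 0$. Choose
$K_1/F$ on which the detection functor of $X$ attains its essential
$p$-dimension, and choose $\alpha_1 \in \cX(K_1)$. Over
$K := K_1((t_1)) \cdots ((t_m))$, let $\alpha$ be the twist of $\alpha_1$
by $(t_1, \dots, t_m)$, placed in the last $m$ factors of $H^1(K, Z)$.

Suppose $K'/K$ is prime to $p$ and $\alpha_{K'}$ descends to
$\beta \in \cX(E)$. The natural valuation $v$ of $K'$ is henselian, so we
may replace $E$ by its henselization in $K'$. Since $X$ is projective, it
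has a point over the residue field $\kappa$ of $E$. As $\kappa$ lies in a
prime to $p$ extension of $K_1$, we get
$\trdeg_F(\kappa) \geqslant \cd_p(X)$. By Hensel's lemma $\cX$ has an
object $\alpha_0$ over the valuation ring of $E$. Let
$a_1, \dots, a_m \in E^*$ represent the last $m$ components of the
difference between $\beta$ and $\alpha_0$. Over $K'$ the difference between
$\alpha_1$ and $\alpha_0$ is represented by units, so
$v(a_i) \equiv v(t_i)$ modulo $\ell \cdot v(K'^*)$. The elements $v(t_i)$
are linearly independent modulo this subgroup. Hence the $v(a_i)$ are
linearly independent over $\bbZ$, and
$\trdeg_F(E) \geqslant \trdeg_F(\kappa) + m \geqslant \cd_p(X) + m$.
\end{proof}

The canonical dimensions which occur here are given by the following two
incompressibility theorems.

\begin{thm} \label{thm.incompressible}
Let $p$ be a prime.

\smallskip
(a) Let $X$ be a product of Severi-Brauer varieties whose classes generate
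a subgroup $D \subset \Br(F)$. Then $\cd_p(X)$ is the minimum of
$\sum_i (\ind(b_i) - 1)$ over all generating sets $\{ b_i \}$ of the
$p$-primary part of $D$. If $D$ is a $p$-group, then $\cd(X) = \cd_p(X)$.

\smallskip
(b) Let $L/F$ be a finite Galois field extension, and let $B$ be a central
simple $L$-algebra which is {\em balanced}, i.e., every Galois conjugate of
$B$ is Brauer-equivalent to a power of $B$. Then
\[ \cd_p(\WR_{L/F} \SB(B)) = [L:F]_p \cdot (\ind(B)_p - 1) \, . \]
\end{thm}

\begin{proof}
For part (a) see~\cite[Theorem 2.1 and Remark 2.9]{KM}. Part (b) is the
case $m = 1$ of~\cite[Corollary 12.1]{KR}.
\end{proof}

\section{Counting moduli}
\label{sect.moduli}

In this section $k$ is algebraically closed and $H$ is a reductive
$k$-group, {\em not necessarily connected}, with Lie algebra $\fh$.

Let $e \in \fh$ be nilpotent. An $\mathfrak{sl}_2$-triple containing $e$
gives a grading $\fh = \bigoplus_i \fh_i$ with $e \in \fh_2$; for $e = 0$
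we take $\fh = \fh_0$. We use the following standard facts;
see~\cite[Chapter 3]{CM}. The filtration $\fh_{\geqslant i}$ depends only
on $e$. Its stabilizer $H_e \subset H$ therefore contains the centralizer
of $e$. The Lie algebra of $H_e$ is the parabolic subalgebra
$\fh_{\geqslant 0}$, so $H/H_e$ is projective. The map
$\ad(e) \colon \fh_{-1} \to \fh_1$ is bijective, and
$[\fh_{\geqslant 0}, e] = \fh_{\geqslant 2}$. In particular, the orbit
$H_e \cdot e$ is open in $\fh_{\geqslant 2}$.

Let $\cN_e$ be the stack of pairs $(Q', s)$, where $Q'$ is an $H_e$-bundle
on $C$ and $s$ is a section of $Q'(\fh_{\geqslant 2})$ which lies in this
open orbit at the generic point of $C$.

\begin{lem} \label{lem.nilpotent}
(a) $\dim \cN_e \leqslant (g-1) \dim H$.

\smallskip
(b) Let $K/k$ be algebraically closed, $Q$ be an $H$-bundle on $C_K$, and
$s$ be a section of $\ad Q$ which is nilpotent at every point. Then
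$(Q, s)$ is induced by an object of $\cN_e(K)$ for some nilpotent
$e \in \fh$.
\end{lem}

\begin{proof}
(a) The deformations of $(Q', s)$ are governed by the complex
\[ \ad(s) \colon Q'(\fh_{\geqslant 0}) \longrightarrow
Q'(\fh_{\geqslant 2}) \]
in degrees $0$ and $1$. Its cokernel is a torsion sheaf, so its second
hypercohomology vanishes. Thus $\cN_e$ is smooth at $(Q', s)$, of dimension
$-\chi(E_0) - \chi(E_1)$, where
$E_i := Q'(\fh_{\geqslant i}/\fh_{\geqslant i+1})$.

The trace form of a faithful representation of $H$ identifies $E_{-i}$ with
the dual of $E_i$. Hence $\deg E_0 = 0$. Moreover,
$\ad(s) \colon E_{-1} \to E_1$ is generically bijective, so
$\deg E_1 \geqslant 0$. By Riemann-Roch,
\[ -\chi(E_0) - \chi(E_1) = (g-1)(\dim \fh_0 + \dim \fh_1) - \deg E_1
\leqslant (g-1) \dim H \, . \]

(b) There are finitely many nilpotent orbits, all defined over $k$. Over a
dense open subset of $C_K$ the section $s$ lies in a single orbit
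$H \cdot e$, and the natural map $H \cdot e \to H/H_e$ turns $s$ into a
section of $Q/H_e$. Since $H/H_e$ is projective, this section extends to
$C_K$. For the resulting reduction $Q'$ of $Q$, the section $s$ lies in the
subbundle $Q'(\fh_{\geqslant 2})$ generically, and hence everywhere.
\end{proof}

The next proposition says that for principal bundles the unipotent radical
may be dropped from~\eqref{e.dim}. For connected groups, estimates of this
kind go back to Beilinson and Drinfeld~\cite[\S2.10]{BD}; see
also~\cite{Ginzburg}.

\begin{prop} \label{prop.moduli}
Let $Q$ be an $H$-bundle on $C_K$ and $U$ be the unipotent radical of
$\Aut(Q)$. Then
\[ t(Q) \leqslant (g-1)\dim H + \dim (\Aut(Q)/U) \, . \]
\end{prop}

\begin{proof}
By Lemma~\ref{lem.descent}(a) we may assume that $K$ is an algebraic
closure of $k(Q)$. The space $\fu := \Lie U \subset H^0(C_K, \ad Q)$
consists of sections which are nilpotent at every point, because
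restriction to a fiber is a homomorphism of algebraic groups. Let $K'$ be
an algebraic closure of the function field of the affine space $\fu$, and
let $s \in \fu \otimes_K K'$ be the generic element. Then
\[ \trdeg_k(K') = t(Q) + \dim U \, . \]
Denote by $S$ the stabilizer of $s$ in $\Aut(Q)_{K'}$.

By Lemma~\ref{lem.nilpotent}(b), the pair $(Q_{K'}, s)$ is induced by some
$\nu \in \cN_e(K')$, and $\Aut(\nu) \subset S$. By
Lemma~\ref{lem.nilpotent}(a), \eqref{e.dim} and Lemma~\ref{lem.descent}(a),
this pair descends to a pair $(Q_0, s_0)$ over an algebraically closed
subfield $K_0 \subset K'$ with
\begin{equation} \label{e.first}
\trdeg_k(K_0) \leqslant (g-1)\dim H + \dim S \, .
\end{equation}
Since $Q_{K'}$ descends to $K_0$, this field contains $k(Q)$ and thus $K$.
The bundles $Q_0$ and $Q_{K_0}$ are isomorphic over $K'$, hence over $K_0$.
Once they are identified, $s$ lies in the $\Aut(Q)$-orbit of $s_0$. This
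orbit is a $K_0$-variety of dimension $\dim \Aut(Q) - \dim S$, and $K'$ is
algebraic over the field generated over $K_0$ by the coordinates of $s$.
Therefore
\begin{equation} \label{e.second}
\trdeg_{K_0}(K') \leqslant \dim \Aut(Q) - \dim S \, .
\end{equation}
Adding~\eqref{e.first} and~\eqref{e.second}, we obtain the desired
inequality.
\end{proof}

\section{Representations over the field of moduli}
\label{sect.rep}

We return to an arbitrary base field $k$. In this section $G$ is adjoint
and $P$ is a $G$-bundle on $C_K$. Then $A := \Aut(P)$ acts faithfully on
the vector bundle $\ad P$.

Choose a maximal torus $T$ of $A$ defined over $K$. Let $\cT$ be the stack
of pairs consisting of an object of the residual gerbe $\cG_P$ and a
maximal torus in its automorphism group. Since maximal tori are conjugate,
$\cT$ is again a gerbe of finite type over $k(P)$, and
$(P, T) \in \cT(K)$.

Over $\overline{K}$, the automorphism group of $(P, T)$ is the normalizer
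$N$ of $T$ in $A$. Its identity component is a Cartan subgroup, and so has
the form $T \times U$ with $U$ unipotent. By~\cite[Lemme 5.11]{BS} there is
a finite subgroup $\Phi_0 \subset N(\overline{K})$ which meets every
component of $N$. Set
\[ R := T \cdot \Phi_0, \qquad \ft := \Lie T, \qquad z := \dim \ft^R \, . \]
Then $R^0 = T$ and $N = U \rtimes R$. Decompose
\begin{equation} \label{e.isotypic}
\ad P_{\overline{K}} = \bigoplus_\lambda V_\lambda \otimes E_\lambda \, ,
\end{equation}
where the $V_\lambda$ are the irreducible representations of $R$ and the
$E_\lambda$ are vector bundles. Denote the rank and the degree of
$E_\lambda$ by $m_\lambda$ and $d_\lambda$. Let $c$ be the rank of the
subbundle of $R$-invariants.

The fiber of a vector bundle on $\cT$ at $(P, T)_{\overline{K}}$ is a
representation of $N$. We will say that a representation of $R = N/U$ is
{\em realizable} if it arises in this way. A virtual representation is
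realizable if it is a difference of two realizable ones. The following
lemma plays the role of the Schur index criterion
of~\cite[Corollary 2.6]{KR}.

\begin{lem} \label{lem.schur}
(a) There are non-zero representations $S_j$ of $R$, no two of which have a
common irreducible component, such that the realizable representations are
exactly the finite direct sums of the $S_j$. In particular, a
representation is realizable as soon as it is realizable as a virtual
representation.

\smallskip
(b) The restriction to $R$ of the fiber of any vector bundle on $\cT$ is
realizable.
\end{lem}

\begin{proof}
(a) Consider the vector bundles on $\cT$ on whose fibers $U$ acts
trivially. The formation of $\Hom$ between two of them commutes with field
extensions, and $R$ is linearly reductive. Hence they form a semisimple
category. Let the $S_j$ be the fibers of its simple objects. For
$i \neq j$ we have $\Hom_R(S_i, S_j) = 0$, again by base change.

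(b) Taking invariants under the unipotent radical repeatedly gives a
canonical filtration by subbundles. The associated graded bundle has the
required fiber.
\end{proof}

\begin{prop} \label{prop.faithful}
The group $R$ has a faithful realizable representation $W$ of dimension
$(g-1)(\dim G - c)$.
\end{prop}

\begin{proof}
Let $\omega$ be the canonical bundle of $C$. The cohomology groups of
$\ad P$ and $\ad P \otimes \omega$ are fibers of vector bundles on $\cT$,
because every coherent sheaf on a gerbe over a field is locally free. By
Lemma~\ref{lem.schur}(b) and Riemann-Roch, the virtual representations
\begin{align*}
a &:= \phantom{-} \chi(\ad P \otimes \omega) =
\sum\nolimits_\lambda ((g-1)m_\lambda + d_\lambda) [V_\lambda] \, , \\
b &:= - \chi(\ad P) =
\sum\nolimits_\lambda ((g-1)m_\lambda - d_\lambda) [V_\lambda]
\end{align*}
are realizable. Write $a = \sum a_j [S_j]$ and $b = \sum b_j [S_j]$. If
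$V_\lambda$ is a component of $S_j$, then $d_\lambda$ has the same sign as
$a_j - b_j$. Note also that the trivial representation is one of the $S_j$.

Let $W := \bigoplus V_\lambda^{\oplus w_\lambda}$, where the sum is taken
over the non-trivial $V_\lambda$, and
\[ w_\lambda := \begin{cases}
2(g-1)m_\lambda, & \text{if $d_\lambda > 0$,} \\
(g-1)m_\lambda, & \text{if $d_\lambda = 0$,} \\
0, & \text{if $d_\lambda < 0$.}
\end{cases} \]
Then $W$ is the sum of the non-trivial $S_j$, taken with multiplicity
$a_j + b_j$, $a_j$ or $0$, according to whether $a_j - b_j$ is positive,
zero or negative. Hence $W$ is realizable.

The Killing form shows that replacing $V_\lambda$ by its dual preserves
$m_\lambda$ and changes the sign of $d_\lambda$. It follows that
$\dim W = (g-1)(\dim G - c)$. It also follows, since $g \geqslant 2$, that
for every non-trivial $V_\lambda$ occurring in~\eqref{e.isotypic}, either
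$V_\lambda$ or its dual occurs in $W$. As $R$ acts faithfully on $\ad P$,
it acts faithfully on $W$.
\end{proof}

The second half of the next proof is a standard argument; cf.~\cite{RV}.

\begin{lem} \label{lem.free}
The representation $V := W \oplus (\ft/\ft^R)$ of $R$ is realizable and
generically free.
\end{lem}

\begin{proof}
The representation $\ft$ is realizable, and hence so is $\ft/\ft^R$, by
Lemma~\ref{lem.schur}(a). Let $R_1$ be the centralizer of $T$ in $R$. The
finite group $R/R_1$ acts faithfully on $\ft/\ft^R$, so the stabilizer in
$R$ of a general point of $\ft/\ft^R$ is $R_1$.

It remains to show that $R_1$ acts generically freely on $W$. This group
preserves the non-zero weight spaces $W_1, \dots, W_n$ of $T$, and acts on
$\prod_i \mathbb{P}(W_i)$ through the finite group $R_1/T$. An element
which fixes a general vector $(w_1, \dots, w_n)$ therefore acts on each
$W_i$ by a scalar. This scalar is $1$, because $w_i \neq 0$. Since $W$ is
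faithful, the element is trivial.
\end{proof}

\section{Upper bounds}
\label{sect.upper}

\begin{thm} \label{thm.adjoint}
Let $G$ be an adjoint semisimple $k$-group. Then
$\ed(P) \leqslant (g-1)\dim G$ for every field $K/k$ and every $G$-bundle
$P$ on $C_K$.
\end{thm}

\begin{proof}
We keep the notation of Section~\ref{sect.rep}. The theorem follows from
the two inequalities
\begin{align}
\ed(P) &\leqslant t(P) + (g-1)(\dim G - c) - z \, , \label{e.cost} \\
t(P) &\leqslant (g-1)c + z \, . \label{e.gain}
\end{align}

To prove~\eqref{e.cost}, let $\cV \to \cT$ be the total space of a vector
bundle realizing the representation $V$ of Lemma~\ref{lem.free}. This is a
stack over $k(P)$ of dimension $\dim V - \dim T - \dim U$. Its fiber over
$(P, T)$ is a vector space over the infinite field $K$. This space
therefore contains a vector $v$ whose stabilizer in $R$ is trivial. The
automorphism group of $\xi := (P, T, v) \in \cV(K)$ is a form of $U$. By
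Lemma~\ref{lem.descent}(b) and~\eqref{e.dim}, applied over $k(P)$, the
object $\xi$ descends to a subfield of $K$ whose transcendence degree over
$k(P)$ is at most
\[ \dim \cV + \dim U = \dim V - \dim T = \dim W - z \, . \]
The bundle $P$ descends to the same field, and~\eqref{e.cost} follows from
Proposition~\ref{prop.faithful}.

To prove~\eqref{e.gain}, we may assume that $k$ and $K$ are algebraically
closed. For $n$ large enough, the finite group
$\Phi := T[n] \cdot \Phi_0$ has the same invariants as $R$ in $\ad P$, and
hence in $\Lie A$. Each point $y$ of the total space of $P$ defines a
homomorphism $\rho_y \colon \Phi \to G$ by the rule
$\varphi(y) = y \cdot \rho_y(\varphi)$. The scheme $\Hom(\Phi, G)$ is a
finite disjoint union of open $G$-orbits, all defined over $k$;
see~\cite{Weil}. Since $P$ is connected, every $\rho_y$ is conjugate to one
homomorphism $\rho$ defined over $k$. Its centralizer $H \subset G$ is a
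reductive $k$-group, and
\[ Q := \{ y \in P \mid \rho_y = \rho \} \]
is an $H$-bundle which induces $P$. In particular, $t(P) \leqslant t(Q)$.

We have $\ad Q = (\ad P)^\Phi$, so $\dim H = c$. The group $\Aut(Q)$ is the
centralizer of $\Phi$ in $A$. Since $(\Lie A)^T = \ft \oplus \Lie U$, its
Lie algebra is
\[ (\Lie A)^R = \ft^R \oplus (\Lie U)^R \, . \]
Thus the identity component of $\Aut(Q)$ is the product of a torus of
dimension $z$ and a unipotent group. Now~\eqref{e.gain} follows from
Proposition~\ref{prop.moduli}.
\end{proof}

We now allow $G$ to be an arbitrary connected reductive group. Let $\cB$ be
a connected component of $\Bun_G$. Being smooth, it is irreducible. The
center $Z$ embeds in the automorphism group of every bundle. Hence $\cB$ is
a $Z$-gerbe over a smooth stack $\cB'$, its rigidification along $Z$;
see~\cite[Appendix A]{AOV}.

\begin{defn} \label{def.central}
A {\em central gerbe} in $\cB$ over a field $F/k$ is the fiber $\cX$ of
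$\cB \to \cB'$ over an $F$-point. Equivalently, it is a $Z$-gerbe over $F$
with a morphism $\cX \to \cB$ which induces the natural inclusion of $Z$ on
automorphism groups. We denote by $e_p(\cB)$ the supremum of $\ed_p(\cX)$
over all $F$ and all central gerbes $\cX$ over $F$. Here $\ed_p(\cX)$ is
computed over $F$.
\end{defn}

\begin{cor} \label{cor.upper}
$\ed_p(\cB) \leqslant (g-1)\dim G + \dim Z + e_p(\cB)$.
\end{cor}

\begin{proof}
Let $P \in \cB(K)$. By Theorem~\ref{thm.adjoint}, the induced
$\overline{G}$-bundle descends to a bundle $\overline{P}$ over a subfield
$K_0$ with $\trdeg_k(K_0) \leqslant (g-1)\dim \overline{G}$. Let $\cL$ be
the $K_0$-stack of liftings of $\overline{P}$ to a $G$-bundle. Then $P$
defines an object $\xi \in \cL(K)$, and $\cL$ becomes isomorphic to
$\Bun_Z$ over $K$. Hence $\dim \cL = (g-1)\dim Z$, and every object of
$\cL$ has automorphism group $Z$.

The residual gerbe $\cX$ of $\xi$ is thus a central gerbe in $\cB$ over
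$F := K_0(\xi)$, and $\trdeg_{K_0}(F) \leqslant g \dim Z$ by~\eqref{e.dim}.
Consequently,
\[ \ed_p(P) \leqslant \trdeg_k(F) + \ed_p(\cX) \leqslant
(g-1)\dim \overline{G} + g \dim Z + e_p(\cB) \, , \]
as claimed.
\end{proof}

\section{A variant of a theorem of Reichstein and Vistoli}
\label{sect.generic}

The genericity theorem of~\cite{RV} bounds the essential dimension of an
object with reductive automorphism group by the essential dimension of the
generic objects of the stack. For principal bundles we can now dispense
with the reductivity assumption.

\begin{thm} \label{thm.generic}
Let $G$ be a connected reductive $k$-group, $\cB$ be a connected component
of $\Bun_G$, and $p$ be a prime or $0$. Then
\[ \ed_p(\cB) = (g-1)\dim G + \dim Z + e_p(\cB) \, . \]
Moreover, $\ed_p(\cB)$ is the supremum of $\ed_p(P)$ over the bundles $P$
which lie over the generic point of $\cB$.
\end{thm}

\begin{proof}
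Let $\cX$ be a central gerbe over $F$. In view of
Corollary~\ref{cor.upper}, it suffices to show that the supremum in the
last assertion is at least $(g-1)\dim G + \dim Z + \ed_p(\cX)$.

First we move $\cX$ to the generic point. By~\cite[Th\'eor\`eme 6.3]{LMB},
there is a smooth connected $F$-variety $Y$ with a smooth morphism
$Y \to \cB'_F$, and a point $y \in Y(F)$ over the point that defines $\cX$.
The completed local ring of $Y$ at $y$ is $F[[s_1, \dots, s_n]]$. The group
$H^2(-, Z)$ of this ring is $H^2(F, Z)$;
see~\cite[Th\'eor\`eme 11.7]{Grothendieck}. Hence the pull-back of
$\cB \to \cB'$ to $F' := F((s_1)) \cdots ((s_n))$ is $\cX_{F'}$. This
exhibits $\cX_{F'}$ as a central gerbe over the generic point of $\cB$, and
$\ed_p(\cX_{F'}) \geqslant \ed_p(\cX)$ by Lemma~\ref{lem.laurent}.

We may thus assume that $\cX \to \cB$ factors through the residual gerbe
$\cG$ of the generic point. Let $\alpha \in \cX(K)$, and let $P$ be its
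image in $\cB(K)$. Then $k(P) \subset F$, and by~\eqref{e.dim},
\begin{equation} \label{e.generic}
t(P) = (g-1)\dim G + \dim \Aut(P) \, .
\end{equation}
Suppose that $K'/K$ is prime to $p$ and $P_{K'}$ descends to a bundle $P_0$
over $K_0$. Both $K_0$ and $F$ contain $k(P)$, so their compositum
$K_1 \subset K'$ satisfies
\[ \trdeg_F(K_1) \leqslant \trdeg_k(K_0) - t(P) \, . \]
The fiber of $\cX_{K_1} \to \cG \otimes_{k(P)} K_1$ over $(P_0)_{K_1}$ is
an algebraic space over $K_1$, which is a form of $\Aut(P)/Z$. The object
$\alpha_{K'}$ comes from a $K'$-point of this space, and so it descends to
the residue field of that point. Using~\eqref{e.generic}, we obtain
\begin{align*}
\ed_p(\alpha) &\leqslant \trdeg_k(K_0) - t(P) + \dim \Aut(P) - \dim Z \\
&= \trdeg_k(K_0) - (g-1)\dim G - \dim Z \, .
\end{align*}
Thus $\ed_p(P) \geqslant (g-1)\dim G + \dim Z + \ed_p(\alpha)$. It remains
to take the supremum over $\alpha$.
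\end{proof}

\begin{remark}
The assumption $g \geqslant 2$ cannot be removed. On an elliptic curve
genericity fails already for vector bundles; see~\cite{BDH}.
\end{remark}

\section{Computation of the correction term}
\label{sect.computation}

From now on we assume that $C$ has a $k$-point $x$.

For a $\overline{G}$-torsor $\tau$ over a field $F/k$, let $\cX_\tau$ be
the $Z$-gerbe of liftings of $\tau$ to a $G$-torsor. Its class is the image
of $\tau$ under the connecting map $H^1(F, \overline{G}) \to H^2(F, Z)$. We
set
\[ e_p(G) := \sup_{F, \, \tau} \, \ed_p(\cX_\tau)
\quad \text{and} \quad e(G) := e_0(G) \, . \]

\begin{thm} \label{thm.pointed}
Let $G$ be a connected reductive $k$-group and $p$ be a prime or $0$. Then
\[ \ed_p(\Bun_G) = (g-1)\dim G + \dim Z + e_p(G) \, . \]
The component of the trivial bundle has the same essential $p$-dimension.
\end{thm}

\begin{proof}
Let $\cX$ be a central gerbe over $F$ in a component $\cB$. Restricting
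bundles to $x$ gives a morphism $\cX \to BG$. Its composition with
$BG \to B\overline{G}$ kills all automorphisms, and so comes from a
$\overline{G}$-torsor $\tau$ over $F$. The resulting morphism of $Z$-gerbes
$\cX \to \cX_\tau$ is an isomorphism. Hence $e_p(\cB) \leqslant e_p(G)$.

Conversely, passing from a torsor to the constant bundle on $C$ makes every
$\cX_\tau$ a central gerbe in the component of the trivial bundle. Now
apply Theorem~\ref{thm.generic}.
\end{proof}

Suppose $G$ is split, and let $\widehat{Z}$ be the character group of $Z$.
For $\chi \in \widehat{Z}$, let $n(\chi)$ be the greatest common divisor of
the dimensions of the representations of $G$ on which $Z$ acts through
$\chi$.

\begin{thm} \label{thm.split}
Let $G$ be a split connected reductive group and $p$ be a prime.

\smallskip
(a) We have
\[ \ed_p(\Bun_G) = (g-1)\dim G + \min \sum_i n(\chi_i)_p \, , \]
where the minimum is taken over all families $\{ \chi_i \}$ in
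$\widehat{Z}$ which map to a basis of $\widehat{Z}/p\widehat{Z}$.

\smallskip
(b) If $Z$ is a finite $p$-group, then $\ed(\Bun_G) = \ed_p(\Bun_G)$.
\end{thm}

\begin{proof}
(a) The class of $\cX_\tau$ defines a homomorphism
$\beta_\tau \colon \widehat{Z} \to \Br(F)$. Let $X$ be as in
Proposition~\ref{prop.detection}(b), and let $D_p$ be the $p$-primary part
of the image of $\beta_\tau$, viewed as a quotient of $\widehat{Z}$.

A family which spans $\widehat{Z}/p\widehat{Z}$ maps to a generating set of
$D_p$. Conversely, a generating set of $D_p$ can be lifted to $\widehat{Z}$
and completed to a family spanning $\widehat{Z}/p\widehat{Z}$ by characters
with trivial image in $D_p$. Hence Theorem~\ref{thm.incompressible}(a)
gives
\[ \cd_p(X) = \min \sum_i (\ind(\beta_\tau(\chi_i))_p - 1) \, , \]
with the minimum as in the statement. A basis of $\widehat{Z}/p\widehat{Z}$
has $\dim Z + s(p)$ elements. By Proposition~\ref{prop.detection}(b),
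\[ \dim Z + \ed_p(\cX_\tau) = \min \sum_i \ind(\beta_\tau(\chi_i))_p \, . \]
By a theorem of Merkurjev, $\ind \beta_\tau(\chi)$ always divides
$n(\chi)$, and if $\tau$ is a generic torsor, then equality holds for every
$\chi$; see~\cite{merkurjev-indexes} and~\cite[Theorem 4.4 and
Remark 4.5]{KM}. Part (a) now follows from Theorem~\ref{thm.pointed}.

(b) Here $s(0) = s(p)$, and the image of $\beta_\tau$ is a $p$-group, so
that $\cd(X) = \cd_p(X)$. Thus $\ed(\cX_\tau) = \ed_p(\cX_\tau)$ for every
$\tau$.
\end{proof}

\section{Some consequences of Theorems~\ref{thm.pointed}
and~\ref{thm.split}}
\label{sect.consequences}

Recall that the canonical dimension $\cd(\PGL_n)$ is the largest value of
$\cd(\SB(B))$, as $B$ ranges over central simple algebras of degree $n$
over field extensions of $k$. It is equal to $n - 1$ if $n$ is a prime
power, by Theorem~\ref{thm.incompressible}(a), and to $3$ if $n = 6$,
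by~\cite{CKM}.

\begin{cor} \label{cor.simple}
Let $G$ be a semisimple group, so that
$\ed(\Bun_G) = (g-1)\dim G + e(G)$.

\smallskip
(a) If $G$ is adjoint, split or not, then $e(G) = 0$. This applies to every
group of type $G_2$, $F_4$ or $E_8$.

\smallskip
(b) For the remaining split simple groups outside type $A$, the value of
$e(G)$ is as follows.
\[ \begin{array}{l|c}
G & e(G) \\ \hline
\mathrm{Spin}_{2n+1}, \; n \geqslant 2 & 2^n \\
\mathrm{Sp}_{2n}, \; n \geqslant 2 & (2n)_2 \\
\mathrm{SO}_{2n}, \; n \geqslant 4 & (2n)_2 \\
\mathrm{Spin}_{2n}, \; n \geqslant 5 \text{ odd} & 2^{n-1} \\
\mathrm{Spin}_{2n}, \; n \geqslant 4 \text{ even} & 2^{n-1} + (2n)_2 \\
\mathrm{HSpin}_{2n}, \; n \geqslant 4 \text{ even} & 2^{n-1} \\
E_6, \text{ simply connected} & 27 \\
E_7, \text{ simply connected} & 8
\end{array} \]

\smallskip
(c) $e(\SL_n) = \cd(\PGL_n) + 1$ for $n \geqslant 2$. In particular,
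$e(\SL_n) = n$ if $n$ is a prime power, and $e(\SL_6) = 4$.
\end{cor}

\begin{proof}
Part (a) is clear, and part (c) follows from
Proposition~\ref{prop.detection}(b).

In part (b) the center is a $p$-group, so Theorem~\ref{thm.split} applies.
The numbers $n(\chi)$ are computed in~\cite{merkurjev-indexes}. For a
non-trivial character $\chi$ they are $2^n$ in type $B_n$, $(2n)_2$ in type
$C_n$, $27$ in type $E_6$, and $8$ in type $E_7$. In type $D_n$ they are
$(2n)_2$ for the vector character and $2^{n-1}$ for the two half-spin
characters. The group $\widehat{Z}$ is cyclic in every case but
$\mathrm{Spin}_{2n}$ with $n$ even. There it is $(\bbZ/2\bbZ)^2$, and the
minimum is attained by the vector character together with one half-spin
character.
\end{proof}

The second line of the table recovers the result of~\cite{DR}. For
non-split groups the Weil transfers in Section~\ref{sect.gerbes} can change
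the answer.

\begin{cor} \label{cor.unitary}
Let $l/k$ be a quadratic field extension and $G = \GU(h)$ be the group of
similitudes of a non-degenerate hermitian form $h$ of rank $n$ over $l/k$.

\smallskip
(a) $\ed_2(\Bun_G) = (g-1)(n^2 + 1) + 2 n_2$.

\smallskip
(b) $\ed_p(\Bun_G) = (g-1)(n^2 + 1) + n_p + 1$ for every odd prime $p$.

\smallskip
(c) If $n$ is a power of $2$, then $\ed(\Bun_G) = (g-1)(n^2+1) + 2n$.
\end{cor}

\begin{proof}
Here $\dim G = n^2 + 1$ and $Z = \WR_{l/k}(\Gm)$. A $\overline{G}$-torsor
$\tau$ over $F$ is an Azumaya algebra $B$ of degree $n$ over
$L := F \otimes_k l$ with a unitary involution, and the class of $\cX_\tau$
is $\pm [B]$. By Proposition~\ref{prop.detection}(a),
$\ed_p(\cX_\tau) = \cd_p(X)$, where $X := \WR_{L/F} \SB(B)$.

If $L$ is a field, then the conjugate of $B$ is the opposite algebra, so
$B$ is balanced. For $p$ prime, Theorem~\ref{thm.incompressible}(b) gives
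\[ \cd_p(X) = [L:F]_p \cdot (\ind(B)_p - 1) \, . \]
The value $\ind(B) = n$ occurs for a generic torsor, since over $l$ it
becomes a generic $\PGL_n$-torsor. If $L = F \times F$, then $X$ is the
product of the Severi-Brauer varieties of two opposite algebras, and
$\cd_p(X) \leqslant n_p - 1$. Thus $e_2(G) = 2(n_2 - 1)$, and
$e_p(G) = n_p - 1$ for odd $p$. Finally,
$e_2(G) \leqslant e(G) \leqslant \dim X = 2(n-1)$. All three parts now
follow from Theorem~\ref{thm.pointed}.
\end{proof}

For vector bundles, Theorem~\ref{thm.generic} gives an unconditional form
of the formula in~\cite{BDH}.

\begin{cor} \label{cor.vector}
Let $\cB$ be the stack of vector bundles of rank $r$ and degree $d$ on $C$,
and set $h := \gcd(r, d)$. Then
\[ \ed(\cB) = (g-1)r^2 + 1 + \cd(\PGL_h) \, , \]
and $\ed_p(\cB) = (g-1)r^2 + h_p$ for every prime $p$.
\end{cor}

\begin{proof}
Let $\cX$ be a central gerbe in $\cB$. The fiber at $x$ and the two
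cohomology groups of the universal bundle are vector bundles of weight $1$
on $\cX$. Hence the index of the class of $\cX$ divides both $r$ and
$d + r(1-g)$, and so it divides $h$.

Conversely, fix a vector bundle $E$ on $C$ of rank $r/h$ and degree $d/h$.
The morphism $B\GL_h \to \cB$ given by $W \mapsto E \otimes W$ shows that
every Brauer class of index dividing $h$ is the class of a central gerbe in
$\cB$. Now apply Proposition~\ref{prop.detection}(a),
Theorem~\ref{thm.incompressible}(a) and Theorem~\ref{thm.generic}.
\end{proof}

\begin{remark}
Our results do not evaluate $\cd(\PGL_n)$ when $n$ has several prime
factors. Corollaries~\ref{cor.simple}(c) and~\ref{cor.vector} show that
finding the absolute essential dimension for $\SL_n$ or $\GL_n$ is
equivalent to this problem, which does not involve the curve. Similarly,
for an arbitrary component $\cB$, or for a curve without rational points,
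Theorem~\ref{thm.generic} reduces $\ed_p(\cB)$ to $e_p(\cB)$, but we do not
give a closed formula for the latter.
\end{remark}

\end{document}
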